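# An extreme steady wave on a viscous falling film

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study periodic travelling waves for the two-dimensional free-boundary Stokes equations on a vertical wall, driven by gravity alone and without surface tension. Abraham and Wheeler showed that such waves form a global curve, which either closes up or degenerates in one of several ways. We determine the outcome for every sufficiently short wavelength. The curve does not close, its waves stay embedded and monotone between crest and trough, and they approach an extreme wave with a stagnation point and a corner at each crest. The corner is neither flat nor cusped, and if it has one-sided tangents then its angle is $60^\circ$. In place of a maximum principle we use a positivity property of the analytic continuation of the surface height into the fluid.

## 1. Introduction

Stokes predicted that the family of steady gravity waves on an ideal fluid ends in a wave with a sharp crest. For viscous fluids, global families of unforced waves were first constructed by Abraham and Wheeler [1], and how these families end was left open. Their curve may be a closed loop. Otherwise the surface may touch itself or the bed, the curvature or velocity may blow up, the inclination may degenerate, or the surface may stagnate. The inviscid arguments which decide between such alternatives rest on a maximum principle, which the viscous problem appears to lack.

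In this paper we settle the question for short waves on the zero Reynolds number branch of [1]. The branch ends in stagnation at the crest, and its limit is a steady viscous wave with a corner. To our knowledge, this is the first construction of a singular travelling wave on a viscous film.

### 1.1. The travelling wave problem on a vertical wall

Let $X$ point down the wall $\{Y=0\}$, and let the fluid occupy a domain $\Omega$ between the wall and a free surface $\mathcal S$ with normal $n$. In a frame moving with speed $\gamma$,
$$
\begin{cases}
-\Delta V+\nabla P=2e_X,\quad \nabla\cdot V=0&\text{in }\Omega,\\
V\cdot n=0,\quad (PI-\nabla V-\nabla V^T)n=0&\text{on }\mathcal S,\\
V=-\gamma e_X&\text{on }Y=0.
\end{cases}\tag{1.1}
$$
We scale the period to be $2\pi$, so that $\Omega$ is the image of a strip of some width $d$ under a conformal map preserving the period. This *conformal depth* $d$ is the wavenumber $k$ of [1], and short waves correspond to large $d$. Waves bifurcate from the Nusselt flow $V=(2dY-Y^2-\gamma)e_X$ at
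$$\gamma_*=d^2+\frac{d^2}{d^2+\cosh^2d}.$$

### 1.2. A viscous corner flow

The first two lines of (1.1) have the explicit solution
$$V=\tfrac14(X^2-Y^2,\,-2XY),\qquad P=2X,\qquad \Omega=\{Y<-\sqrt3\,|X|\}.\tag{1.2}$$
This wedge of angle $60^\circ$ plays the part of Stokes' $120^\circ$ corner flow.

### 1.3. Statement of main results

**Theorem 1.1** (Global curve). *There is $d_0$ such that for every $d\ge d_0$, problem (1.1) has a continuous, locally analytically parameterisable curve of $2\pi$-periodic solutions of conformal depth $d$, indexed by $\tau\ge0$. It starts at the Nusselt flow with speed $\gamma_*$ and has the following properties.*

(a) *For $\tau>0$ the surface is an embedded real-analytic curve, symmetric about $X=0$ and disjoint from the wall. Along it $V\neq0$, and $Y$ decreases strictly from a crest on $X=0$ to a trough on $X=\pi$. In particular, the curve is not a closed loop.*

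(b) *The value of $|V|$ at the crest tends to zero as $\tau\to\infty$.*

**Theorem 1.2** (Extreme wave). *Every sequence $\tau_j\to\infty$ has a subsequence along which the speeds converge and the conformal maps converge uniformly on the closed strip. The limit solves (1.1) and satisfies Theorem 1.1(a), except that analyticity and $V\ne0$ fail at the crests. Near the crest $(0,Y_c)$, with $r$ the distance to it, the following hold.*

(a) (Stagnation) $|V|\le Cr^2$ *and* $|\nabla V|+|P|\le Cr$.

(b) (Corner) *On $\mathcal S$,*
$$C^{-1}|X|\le Y_c-Y\le C|X|,\qquad \limsup_{r\to0}\frac{Y_c-Y}{|X|}\ge1 .$$

(c) (Angle) *If $(Y_c-Y)/|X|$ has a limit along $\mathcal S$, then the limit is $\sqrt3$, and the rescalings of the flow about the crest converge to (1.2).*

Parts (a) and (b) are unconditional. They exclude a differentiable crest, a cusp, and the inviscid angle of $120^\circ$. We do not prove that the limit in (c) exists, so an angle which oscillates between fixed bounds as $r\to0$ remains possible. Nor do we claim that the surfaces are graphs over the wall. The heights of the waves are exponentially small in $d$, although their slopes are not.

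### 1.4. Review of previous work

The linear theory of falling films goes back to Benjamin [4] and Yih [18]. Rigorous work on travelling viscous surface waves began with the forced waves of Leoni and Tice [10], and large forced waves were found by Banihashemi and Nguyen [3]. Waves driven by gravity alone include the bores of Stevenson and Tice [15] and the roll waves of [1], which is the work closest to ours. All of these have regular surfaces.

For ideal fluids, Toland [17] proved that an extreme wave exists and that its angle is $120^\circ$ if the slope has a limit at the crest. Theorem 1.2 is a viscous counterpart of that result. The inviscid limit was later shown to exist by Amick, Fraenkel and Toland [2] and by Plotnikov [12].

Our reformulation uses the classical complex variable method for plane Stokes flow; see Richardson [14] and Hopper [9]. Continuing a free boundary by means of a complex differential equation is an idea of Lewy [11]. The complex singularities of inviscid waves were studied by Grant [8] and Tanveer [16], and positivity along a branch cut was used by Plotnikov and Toland [13]. These works suggested the property we use here. The global continuation relies on the theory of Dancer [7] and Buffoni and Toland [5].

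### 1.5. Outline of the paper

Section 2 reduces (1.1) to two equations on the surface. Section 3 introduces *Pick waves*, whose height and velocity continue into a half period with non-negative imaginary parts. Section 4 estimates these waves near the crest. Section 5 shows that the Pick property cannot be lost when $d$ is large, and Section 6 proves the theorems. Two elementary lemmas are in Appendix A.

## 2. Preliminaries

### 2.1. Reformulation in conformal variables

Write $s=t+ix$. The surface will correspond to $t=0$ and the wall to $t=d$. Let $A_k$ be the algebra of functions $F=\sum F_ne^{ns}$ on $t=0$ with real coefficients and $\sum(1+|n|)^k|F_n|<\infty$. Our unknowns are
$$y=\sum_{n\ge1}2y_n\cosh ns,\qquad v=-q+\sum_{n\ge1}2v_n\cosh ns$$
in $A_2$, and $q$ is the bifurcation parameter. Define $Z=d-Y+iX$ by
$$Z(s)=s+\sum_{n\ge1}2y_n\frac{\sinh n(s-d)}{\sinh nd},\qquad\text{so that}\quad Z(s)+Z(-s)=-2y(s).\tag{2.1}$$
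Then $Y=d+y$ on $t=0$ and $Y=0$ on $t=d$. We assume that
$$v<0\ \text{ on }t=0,\qquad Z_s\ne0\ \text{ for }0\le t\le d.\tag{2.2}$$
With a prime denoting $d/dZ$, set
$$U=vZ_s,\qquad h=y-U',\qquad \kappa=\tfrac12y^2-(Uy)',\qquad K=d\,h+\kappa.\tag{2.3}$$
Our problem is the requirement that
$$h,\kappa\text{ extend holomorphically to }0<t<2d,\text{ with }K\text{ and }K'+h\text{ real on }t=d.\tag{2.4}$$

**Lemma 2.1.** *If (2.2) and (2.4) hold and $Z$ is injective, then (1.1) has a solution in the image of $Z$, with $V_1+iV_2=U$ on $\mathcal S$.*

*Proof.* Write $V=V_1+iV_2$ and $\eta=Y-d=-\operatorname{Re}Z$, and put
$$\overline V=\eta h-\kappa-\operatorname{Re}\!\int h\,dZ-\eta^2+C,\qquad P=-2\operatorname{Im}h,\tag{2.5}$$
with $C$ real. Both functions are periodic. We compute
$$\tfrac12(\operatorname{curl}V+i\operatorname{div}V)=\partial_{\bar Z}\overline V=\eta-\operatorname{Re}h,\qquad \Delta\overline V=-2-2h',\qquad P_X-iP_Y=-2h',$$
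which gives the interior equations.

On the surface, $Z_s=X_x+iy_x$ and $Uy'=-i\operatorname{Im}U$, while $\operatorname{Re}\int h\,dZ=-\frac12y^2-\operatorname{Re}U$ up to a constant. Hence $V=U$ for a suitable $C$, and this vector is tangential. With $z=X+iY$, the stress condition reads $P+2\,dV/dz-i\operatorname{curl}V=0$, where the derivative is taken along $\mathcal S$. It holds because $dV/dz=i(y-h)$.

On the wall, $V_2=\operatorname{Im}K=0$ and $\partial_XV_1=\operatorname{Im}(K'+h)=0$. The constant value of $V_1$ defines $-\gamma$. ∎

We shall read (2.3) as a differential equation for $(U,y)$ whose coefficients are holomorphic in the fluid:
$$U'=y-h,\qquad Uy'=hy-\tfrac12y^2-\kappa=b-\tfrac12U'^2,\qquad b:=\tfrac12h^2-\kappa.\tag{2.6}$$
Equivalently,
$$U(U''+h')+\tfrac12U'^2=b.\tag{2.7}$$

### 2.2. Functional framework

Let $\lambda_n=e^{-2nd}$ and $\mathcal M_nF=(F_n-\lambda_nF_{-n})/n$ for $n\ge1$. The common kernel $\mathcal W\subset A_0$ of the $\mathcal M_n$ is the algebra of functions which extend holomorphically to $0<t<2d$ and are real on $t=d$. Under (2.2) it contains $Z_s$, $1/Z_s$ and $\log Z_s$. Thus (2.4) is equivalent to
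$$\mathcal F(q,y,v+q):=\big(\mathcal M_n(hZ_s)+2\lambda_nK_{-n},\ \mathcal M_n(KZ_s)\big)_{n\ge1}=0.$$
We measure each component in the norm $\sum n^2|\cdot|$. The domain of $\mathcal F$ is the open set $\mathcal U$ on which (2.2) holds, $q<\delta$ and $|y_1|<\delta$. The small absolute constant $\delta$ is fixed in Section 5.

**Lemma 2.2.** *The map $\mathcal F$ is real analytic, and its derivative with respect to $(y,v+q)$ is Fredholm of index zero. At $(q,0,0)$ this derivative is singular precisely when*
$$q=q_n:=d^2/(n^2d^2+\cosh^2nd).$$
*Its kernel is then one-dimensional, lies in the $n$th mode, and satisfies the transversality condition. For $n=1$ it is spanned by an element with $y_1,v_1>0$.*

*Proof.* Let $\Pi$ project onto positive indices. For $G\in\mathcal W$ we have $\|\Pi(FG)\|_{A_2}\le C\|F\|_{A_2}\|G\|_{A_0}$. Since $\mathcal M_nF_s=F_n+\lambda_nF_{-n}$, this gives analyticity. It also shows that, up to compact terms, the derivative is
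$$(\dot y,\dot v)\mapsto-\big(T\Pi\dot v,\ T\Pi((d+y)\dot v+v\dot y)\big),\qquad TF=\Pi(Z_sF).$$
The Toeplitz operators with symbols $\exp(a\log Z_s)$, $0\le a\le1$, are invertible modulo compact operators, so $T$ has index zero. Multiplication by $v$ is invertible, and the Fredholm claim follows.

At $(q,0,0)$ the modes decouple. With
$$a_n=(1-\lambda_n)y_n-n(1+\lambda_n)v_n+\frac{4qn^2\lambda_n}{1-\lambda_n}y_n,$$
the two linearised equations are equivalent to
$$d\,a_n+qn(1+\lambda_n)y_n=0,\qquad\big(q\cosh^2nd-d^2(1-qn^2)\big)y_n=0 .$$
The determinant has a simple zero at $q_n$, which gives the remaining claims. ∎

**Lemma 2.3.** *On any bounded set of zeros of $\mathcal F$ on which (2.2) holds uniformly, $y$ and $v$ are holomorphic and uniformly bounded in a fixed neighbourhood of $t=0$. Such a set is therefore precompact.*

*Proof.* The functions $h$, $\kappa$ and $Z_s^{\pm1}$ are uniformly bounded in the closed strip. Solve (2.6) by Picard iteration in right half-discs centred on $t=0$. The solution agrees with the given $(U,y)$ on the diameter. There $y$ and $v=U/Z_s$ are real, so they extend by reflection. ∎

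### 2.3. Abstract bifurcation theory

We use [5, Theorems 9.1.1 and 9.2.2], with the alternatives formulated as in [6, Theorem 6].

**Theorem 2.4.** *Let $\mathcal F(\lambda,u)$ be a real-analytic map between Banach spaces, defined on an open set $\mathcal U\supset\mathbb R\times\{0\}$, with $\mathcal F(\lambda,0)=0$. Suppose that:*

(i) *$D_u\mathcal F$ is Fredholm of index zero at each zero of $\mathcal F$.*

(ii) *At $(\lambda_*,0)$ its kernel is spanned by $u_*$, transversality holds, and $\lambda$ is not constant along the local bifurcating curve.*

(iii) *$\mathcal U$ is exhausted by closed bounded sets $\mathcal Q_j$, each meeting $\mathcal F^{-1}(0)$ in a compact set.*

(iv) *A closed cone $\mathcal K$ contains the half of the local curve tangent to $u_*$. The only nonzero elements of $\mathcal K$ in any $\ker D_u\mathcal F(\lambda,0)$ are positive multiples of $u_*$, with $\lambda=\lambda_*$.*

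(v) *The zeros with $u\in\mathcal K\setminus\{0\}$ form a relatively open subset of $\mathcal F^{-1}(0)$.*

*Then this half extends to a continuous, locally analytically parameterisable curve of zeros $(\lambda(\tau),u(\tau))$, with $u(\tau)\in\mathcal K\setminus\{0\}$ for all $\tau>0$. For each $j$, the curve lies outside $\mathcal Q_j$ for all large $\tau$.*

We take for $\lambda$ the image of $q$ under an analytic diffeomorphism $(0,\delta)\to\mathbb R$. If necessary, we add $y_1$ to it to make it non-constant along the local curve.

## 3. Continuation into the fluid

Let $\mathcal R=\{0<t<d,\ 0<x<\pi\}$. We call its sides $t=0$, $t=d$, $x=0$ and $x=\pi$ the *surface*, *wall*, *axis* and *top*.

Let $\mathcal K$ consist of the pairs $(y,v+q)$ whose components extend from the open surface side to holomorphic functions on $\mathcal R$ with non-negative imaginary parts. By reflection and Harnack's inequality, $\mathcal K$ is a closed cone. A *Pick wave* is a zero of $\mathcal F$ in $\mathcal U$ with $(y,v+q)\in\mathcal K\setminus\{0\}$.

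For a Pick wave, (2.6) holds throughout $\mathcal R$. If $y=0$, then $\mathcal F=0$ forces $v=-q$. Hence $\operatorname{Im}y>0$ in $\mathcal R$. By Hopf's lemma, $y(ix)$ is strictly decreasing on $(0,\pi)$, and $v(ix)$ is non-increasing.

The function $\operatorname{Im}Z_s$ equals $y_x<0$ on the surface and vanishes on the other three sides. So $\operatorname{Im}Z_s<0$ in $\mathcal R$, and
$$D(u):=Z_s(u)\ \text{ is positive and decreasing for }0\le u\le d.$$
On the axis we take boundary values from $\mathcal R$ and write
$$\nu=\operatorname{Im}y,\qquad\mu=\operatorname{Im}v,\qquad m=\operatorname{Im}U=\mu D.$$

**Lemma 3.1.** *For a Pick wave, $y$ and $v$ continue analytically across the closed top, where they are real and $v<0$. On $[0,d)$ there are two possibilities. Either they are analytic and real, in which case we set $s_0=d$, or there is a branch point $s_0\in(0,d)$ with the following properties.*

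(a) *They are analytic and real on $[0,s_0)$.*

(b) *With $\omega=(s_0-s)^{1/3}$, the functions $\omega y$ and $-v/\omega^2$ are real-analytic functions of $\omega$, positive at $\omega=0$.*

(c) *They continue analytically across $(s_0,d]$, and $\nu>0$ on $(s_0,d)$.*

*In either case*
$$m(u)=\int_0^u\nu D\,dt,\qquad \operatorname{Im}(Uy)(u)=\tfrac12\operatorname{Im}\int_0^uy^2\,dZ=\int_0^u\operatorname{Re}y\,dm.\tag{3.1}$$
*In particular, $m$ and $\mu$ are non-decreasing.*

*Proof.* By Lemma A.2, the real solution of (2.6) continues along the top and the axis for as long as $U$ stays away from zero. Because $\operatorname{Im}v\ge0$, the function $v$ is non-increasing along the top and non-decreasing along the axis. This settles the top.

Suppose that $U$ first reaches zero at a point $s_0<d$ of the axis, and let $Z_0=Z(s_0)$. By Lemma A.2, $UU'^2$ has a limit there. If the limit is zero, then (A.1) gives
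$$U'^2=2b-h'U+\frac1U\int_{Z_0}^Z(h''U^2-2b'U)\,dZ.\tag{3.2}$$
As $|U|$ is monotone, $U'^2\to2b(Z_0)$. This is positive, since $U'=v_s+vZ_{ss}/Z_s$ and $v_s$ is bounded below by Hopf's lemma. The square root of (3.2) then defines a contraction for $U'$, both on a short interval and on a small disc. So the solution passes analytically through $Z_0$. Beyond this point $v>0$, and the solution remains real.

If the limit is nonzero, put $p=(-U)^{1/2}$ and $\varrho=pU'$. Then (2.7) becomes
$$\frac{dZ}{dp}=-\frac{2p^2}\varrho,\qquad\frac{d\varrho}{dp}=\frac{2p(b+h'p^2)}\varrho,\tag{3.3}$$
which is regular at $p=0$, $\varrho>0$. Since $y=h+\varrho/p$, we obtain (b).

Taking imaginary parts in (2.3) gives (3.1) for as long as the solution continues. Thus $m$ is positive and non-decreasing past $s_0$, so $U$ does not vanish again. Finally, if $\nu$ vanished at a point of $(s_0,d)$, Hopf's lemma would give $y'>0$ there. But $Uy'=b-\frac12(y-h)^2$ would be real, contradicting $m>0$. ∎

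## 4. Uniform estimates

In this section we consider a Pick wave with $d\ge10$ and $\delta$ small. All implied constants are absolute, and $p$ denotes an absolute exponent which may change from line to line. Put $\alpha=y_1+v_1$. Since $v<0$, we have $0\le v_1\le q$, and so $0<\alpha<2\delta$.

### 4.1. Representation formulas

Let $F$ be $y$ or $v+q$. Monotonicity gives $|F_n|\le F_1$. Green's identity gives
$$f_n(t):=\int_0^\pi\operatorname{Im}F(t+ix)\sin nx\,dx=\pi F_n\sinh nt-\int_0^t\sinh n(t-u)\operatorname{Im}F(u)\,du.$$
Since $|f_n|\le nf_1$ and $\mu$ is non-decreasing, we deduce that
$$\int_0^4\nu\,du+\mu(4)\lesssim\alpha,\qquad |v_n|\lesssim\frac\alpha n,\qquad F_n\ge-n\alpha\frac{\sinh d}{\sinh nd}.\tag{4.1}$$
The bound $f_1\le\pi\alpha\sinh t$, Harnack's inequality and reflection control $F_s$. Also $-\pi F(i\pi)=\int_0^\pi x|F_x|\,dx\lesssim\alpha$. Therefore
$$|F(s)|\lesssim\alpha e^tx^{-p}\quad(0\le t\le d-1,\ 0<x\le\pi).\tag{4.2}$$
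In particular, $y\ge-C\alpha$ on the surface and $\|y\|_{L^1}\lesssim\alpha$.

By (2.1), $Z-s$ and its derivatives are $O(\alpha e^{-t})$ for $\frac12\le t\le d$. For $0\le t\le3$, $Z-s$ is a Cauchy integral of $y$ plus an analytic $O(\alpha)$ term, so $|Z_s-1|\lesssim\alpha x^{-p}$. The second identity in (2.1) continues $Z$ to the left of the surface.

Let $d\sigma=2\nu(u)\,du/(\pi u)$. Subtracting the Cauchy integrals of the jumps across the real axis and applying Lemma A.1(a), we find for $|s|\le\frac32$ that
$$
\begin{aligned}
y(s)&=y(0)+\int_0^2\frac{s^2\,d\sigma(u)}{u^2-s^2}+O(\alpha s^2),\\
v(s)&=v(0)+\frac2\pi\int_0^2\frac{s^2\mu(u)\,du}{u(u^2-s^2)}+O(\alpha s^2),\\
Z_s(s)&=1+\int_0^2\frac{u\,d\sigma(u)}{(u+s)^2}+O(\alpha),
\end{aligned}\tag{4.3}
$$
with holomorphic remainders.

### 4.2. Estimates near the crest

We describe the crest at scale $x$ by
$$X(x)=\operatorname{Im}Z(ix),\qquad E(x)=y(0)-y(ix),\qquad N(x)=x\,\partial_xE,\qquad R(x)=x|\partial_xv(ix)|,$$
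$$M(x)=\int_0^xX\,dE,\qquad Q(x)=\int_0^xM\,dE.$$
Thus $X$, $E$ and $M$ are the half-width, height and half-area of a cap of the wave. For $x\le1$, (4.3) gives
$$X(x)\asymp x+\int_0^2\frac{ux\,d\sigma}{u^2+x^2}\asymp xD(x),\qquad N(x)=\int_0^2\frac{2u^2x^2\,d\sigma}{(u^2+x^2)^2}+O(\alpha x^2)\lesssim X(x).\tag{4.4}$$
By this and the boundary Harnack inequality, $X$, $N$ and $R$ change by bounded factors when $x$ does. Hence $N^2\lesssim NX\lesssim M$. Moreover, for $|s|\asymp x$ in the first quadrant,
$$|y(s)-y(ix)|\lesssim N(x)\Big(\frac x{\operatorname{Im}s}\Big)^p,\quad|v(s)-v(ix)|\lesssim R(x)\Big(\frac x{\operatorname{Im}s}\Big)^p,\quad|Z_s|\lesssim\frac{X(x)}x.\tag{4.5}$$

**Lemma 4.1.** *For $\ell\le\frac12$, with capital letters evaluated at $\ell$,*
$$m(\ell)\lesssim M\lesssim m(2\ell)+NX,\qquad Q\lesssim NX(N+R/\ell).$$
*In particular, $M(\frac12)\lesssim\alpha$ and $Q(\frac12)\lesssim\alpha^2$.*

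*Proof.* Let $c=y(i\ell)$ and $\ell<u<2\ell$. Deforming the paths in (3.1) through $i\ell$ gives
$$m(u)=M+\operatorname{Im}\int_{i\ell}^u(y-c)\,dZ,\qquad\operatorname{Im}\big(U(y-c)\big)(u)=Q+\tfrac12\operatorname{Im}\int_{i\ell}^u(y-c)^2\,dZ.$$
Since $v(i\ell)<0$, the left-hand side of the second identity is at most $\operatorname{Im}\big((v-v(i\ell))(y-c)Z_s\big)$. Now average over $u$, using Lemma A.1(b) and (4.5). ∎

The next estimate rules out spikes and narrow necks.

**Proposition 4.2.** *There is an absolute $\beta>0$ such that, for $x\le\ell\le\frac14$,*
$$E(\ell)^2\lesssim M(\ell)\lesssim X(\ell)^2,\qquad R(\ell)\lesssim\ell X(\ell),$$
$$Z(\ell)-Z(0)\asymp X(\ell),\qquad X(x)\lesssim(x/\ell)^\beta X(\ell).$$

*Proof.* For $x\le\ell\le\frac12$ we have $\sigma(x/2,x]\lesssim N(x)+\alpha x^2\lesssim M(\ell)^{1/2}+\ell$. By (4.4),
$$X(x)\lesssim X(\ell)+M(\ell)^{1/2}.\tag{4.6}$$
Suppose that $\ell\le\frac14$ and that $M\le\Lambda X^2$ on $[\ell,\frac12]$, where $\Lambda\ge1$. For $u$ in this interval, $X(u)^2\ge M(\ell)/\Lambda$. Lemma 4.1 and (4.6) then give
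$$\frac{\mu(u)}u\lesssim\frac{M(u)}{X(u)}\lesssim\Lambda X(\ell)+\Lambda^{1/2}\big(E(u)-E(\ell)\big).$$
By (4.4), $\ell\int_\ell^{1/2}Nu^{-2}du\lesssim X(\ell)$. Since $\mu$ is non-decreasing, (4.3) yields
$$R(\ell)\lesssim\ell^2\int_\ell^{1/2}\frac{\mu(u)}{u^3}\,du+\alpha\ell^2\lesssim\Lambda\ell X(\ell).\tag{4.7}$$
So $Q(\ell)\lesssim\Lambda X(\ell)^3$ by Lemma 4.1. Using (4.6) again,
$$M(\ell)^2=2\int_0^\ell X\,dQ\lesssim\Lambda^{3/2}X(\ell)^4 .$$
For a large absolute $\Lambda$, this is incompatible with $M(\ell)=\Lambda X(\ell)^2$. Since $M/X^2$ is continuous, and uniformly bounded on $[\frac14,\frac12]$, we conclude that $M\lesssim X^2$ everywhere. Now (4.7) gives the bound on $R$.

Next, $E=\int dM/X\lesssim M^{1/2}$. By (4.3),
$$X(\ell)\lesssim Z(\ell)-Z(0)\lesssim E(\ell)+X(\ell)\lesssim\ell Z_s(\ell).$$
Integrating this differential inequality gives the last claim. ∎

We record some consequences. Since $E^3\lesssim Q$, we have $\sigma(0,2]\lesssim\alpha^{2/3}$. Also $R(x)\lesssim\min(\alpha,x)$, and $X\gtrsim x$ gives $\|y\|_{L^2}^2\lesssim Q(\frac12)+\alpha^2$. Therefore, on the surface $0<x<\pi$,
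$$\|y\|_\infty+\|v+q\|_\infty+\|Z_s-1\|_{L^1}+\|x(Z_s-1)\|_\infty\lesssim\alpha^{2/3},\quad\|y\|_{L^2}\lesssim\alpha,\quad X-x\ge-C\alpha.\tag{4.8}$$
For $x\le\frac14$ we also have
$$|v(ix)-v(0)|\lesssim xX(x).\tag{4.9}$$

**Lemma 4.3.** *If $s_0\le\frac18$, then $|v(0)|\lesssim s_0X(s_0)$.*

*Proof.* Write $\ell=s_0$, $X=X(\ell)$, $c=y(0)$, $\rho=-v(0)$ and $z=Z_{ss}/Z_s$. By (4.3), $z=O(1/|s|)$ for $|\arg s|\le\pi/6$. From (2.3),
$$
\begin{aligned}
h-c-\rho z&=(y-c)-v_s-z(v+\rho),\\
\kappa^c:=\kappa-ch+\tfrac12c^2&=\tfrac12(y-c)^2-\big(v(y-c)\big)_s-zv(y-c).
\end{aligned}\tag{4.10}
$$
The left-hand sides are holomorphic across the axis. By (4.5), (4.9) and Lemma A.1(a), they are $O(X)$ and $O(X^2+\rho X/\ell)$ on $[\ell/2,\ell]$. Likewise $y-c=O(X)$ and $v+\rho=O(\ell X)$ at $s=\ell/2$.

Suppose that $\ell X/\rho$ is small. In the variable $s/\ell$, (4.10) is a system for $(v+\rho)/(\ell X)$ and $v(y-c)/(\rho X)$. It is a small perturbation of a linear system with bounded coefficients and data. Hence $v=-\rho+O(\ell X)$ up to $s=\ell$, contradicting $v(s_0)=0$. ∎

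## 5. Short wave regime

Put $\varepsilon=2d^2e^{-2d}$. Here $o(1)$ denotes a quantity which is arbitrarily small, uniformly over Pick waves, when $\delta$ is small and $d$ is large.

### 5.1. Bound for the wavespeed

**Proposition 5.1.** *For small $\delta$ and large $d$, every Pick wave satisfies $\alpha\lesssim q\asymp\varepsilon$ and $y_1=(\frac12+o(1))\alpha$. Locally uniformly in $z=Z-d$,*
$$h=\hat h_0-2d\alpha e^{-d}(e^z+o(1)),\qquad\kappa=2d^2\alpha e^{-d}(e^z+o(1)),\tag{5.1}$$
*where $\hat h_0=O(\alpha)$ is a real constant.*

*Proof.* By (4.2) and Lemma A.1(a), $h=O(\alpha)$ and $\kappa=O(\alpha(\alpha+q))$ for $1\le t\le3$. Expand $h=\sum\hat h_ne^{nZ}$ and $\kappa=\sum\hat\kappa_ne^{nZ}$. For $n\ge0$ we then have $|\hat h_{-n}|\lesssim\alpha e^{2n}$ and $|\hat\kappa_{-n}|\lesssim\alpha(\alpha+q)e^{2n}$. The wall conditions in (2.4) say that
$$\hat h_n=\lambda_n\big((1-2nd)\hat h_{-n}-2n\hat\kappa_{-n}\big),\qquad\hat\kappa_n=\lambda_n\big(2nd^2\hat h_{-n}+(1+2nd)\hat\kappa_{-n}\big).\tag{5.2}$$

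For fixed $n\neq0$, we compute $(hZ_s)_n$ once on $t=2$ and once on $t=0$. By (4.8), the result is $\hat h_n=y_{|n|}-nv_{|n|}+o(\alpha)$. Combining this with (5.2),
$$\hat h_{-1}=\alpha+o(\alpha),\qquad y_n=nv_n+o(\alpha)\quad(n\ge1).$$
So $y_1,v_1=\frac12\alpha+o(\alpha)$, whence $\alpha\lesssim q$ and $\|v\|_\infty\lesssim q$. Moreover,
$$\hat\kappa_1=(1+o(1))\varepsilon\alpha,\qquad|\hat\kappa_1|\lesssim\alpha q.$$
To obtain $q\asymp\varepsilon$, it remains to show that $\hat\kappa_1\gtrsim\alpha q$.

As above, $\hat\kappa_1=\frac12(y^2Z_s)_1-(vy)_1+o(\alpha q)$. By (4.8) and $y\ge-C\alpha$,
$$\big(y^2(Z_s-1)\big)_1=\frac2\pi\int_0^\pi(X-x)\,y\,dE+O(\alpha^{8/3})\ge-C\alpha^{7/3}.$$
Consequently,
$$\hat\kappa_1\ge qy_1+\sum_{n\ge1}(y_ny_{n+1}-v_ny_{n+1}-v_{n+1}y_n)-o(\alpha q).$$
By (4.1) and $\|y\|_{L^2}\lesssim\alpha$, the terms with $n>J$ contribute at least $-(CJ^{-1/2}+o(1))\alpha^2$. For fixed $J$, the others contribute
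$$\sum_{n\le J}(n^2-n-1)v_nv_{n+1}+o(\alpha^2)\ge-v_1v_2-o(\alpha^2).$$
The mean of $v(1+\cos x)^2$ is negative and $v_2\le v_1$, so $v_2<\frac35q$. Taking $J$ large gives $\hat\kappa_1\ge\alpha q/6$.

Finally, (5.1) follows by summing the series with (5.2). ∎

On the wall, where $z=iX$, (5.1) gives an absolute $c>0$ such that
$$
\begin{aligned}
\operatorname{Im}h&\le-c\,d\alpha e^{-d}\sin X&&(0\le X\le\pi),\\
\operatorname{Re}\kappa-\tfrac12(\operatorname{Re}h)^2&\ge c\,d^2\alpha e^{-d}&&(0\le X\le\pi/3).
\end{aligned}\tag{5.3}
$$
In particular, $b<0$ at $s=d$.

**Lemma 5.2.** *For large $d$, the functions $U,y$ of any Pick wave continue analytically to the part $\pi/3\le X\le\pi$ of the wall. There $\operatorname{Re}U<0$ and $|y|<1$.*

*Proof.* Take any sequence of Pick waves with $d\to\infty$, and let $A=|v(d-1+i\pi)|$. By (4.2), $q\le A\lesssim\varepsilon e^d\to0$. After reflection across the top, $-v/A$ omits $(-\infty,0]$. So along a subsequence, $-U/A$ converges to a function $w(z)$ on $\{\operatorname{Re}z<0,\ 0<\operatorname{Im}z<2\pi\}$, with $\arg w\in(-\pi,0]$ for $\operatorname{Im}z\le\pi$.

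By (2.7) and (5.1), $ww''+\frac12w'^2=-Be^z$ for some finite $B\ge0$. Hence $\xi=w^{3/2}$ satisfies
$$\xi''=-\tfrac32Be^zw^{-1/2}.$$
On the top, $w$ is positive and non-decreasing. By normality of its translates, $w$ tends locally uniformly to a constant $w_\infty\ge0$ as $\operatorname{Re}z\to-\infty$.

On the line $\operatorname{Im}z=X\in[\pi/3,\pi)$, the function $\xi''$ takes values in the sector $X-\pi\le\arg\le X-\pi/2$. Integrating from $-\infty$, so do $\xi'$ and $\xi-w_\infty^{3/2}$. This sector and $\mathbb R_+$ generate a convex cone of opening at most $2\pi/3$. It follows that $\xi$ stays away from zero as $\operatorname{Re}z\uparrow0$, and that $\arg w\in[-4\pi/9,0]$. Both facts are clear for $X=\pi$.

By Lemma A.2, $w$ continues to the stated part of the wall. By continuous dependence, $-U/A\to w$ in $C^1$ there. Thus $\operatorname{Re}U<0$ and $y=U'+h\to0$. ∎

We now fix $\delta$ and $d_0$ so that these results hold for $d\ge d_0$, and so that $q,\alpha<\delta/2$ for all Pick waves.

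### 5.2. Preservation of the Pick property

**Proposition 5.3.** *For $d\ge d_0$, every zero of $\mathcal F$ sufficiently close to a Pick wave is a Pick wave.*

*Proof.* We first show that a Pick wave is non-degenerate along the closed wall.

*The open wall.* Suppose that $v\to0$ along a horizontal segment ending on the open wall. By (5.3), $v_s=y-h-vZ_{ss}/Z_s$ has positive imaginary part near the endpoint. This contradicts $\operatorname{Im}v\ge0$. So by Lemma A.2 the solution continues across the open wall, where $U\ne0$ and $\operatorname{Im}U\ge0$.

Suppose that $y$ is real at a point of the open wall. By Hopf's lemma, $y'=-ia$ there with $a>0$. Since $\operatorname{Im}\kappa=-d\operatorname{Im}h$, the real and imaginary parts of (2.6) read
$$a\operatorname{Im}U=y\operatorname{Re}h-\tfrac12y^2-\operatorname{Re}\kappa,\qquad-a\operatorname{Re}U=(y+d)\operatorname{Im}h.$$
The first is impossible for $X\le\pi/3$, by (5.3). The second is impossible for $X\ge\pi/3$, by (5.3) and Lemma 5.2. Hence $\operatorname{Im}y>0$ on the open wall.

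*The corner $d+i\pi$.* Here $y'\le0$, $h'>0$ and $\kappa'=-d\,h'$. If $y'=0$, differentiating (2.6) gives $Uy''=(y+d)h'>0$. Then $y''<0$, which makes $\operatorname{Im}y$ negative at nearby points of $\mathcal R$. So $y'<0$.

*The corner $d$.* If $y$ is real at a point of the axis at or near $d$, then $Uy'\le b<0$ there. If $s_0<d$ and $\nu(d)=0$, this and $m(d)>0$ give $\operatorname{Im}y'(d)>0$, contradicting $\nu\ge0$. So $\nu(d)>0$ in this case. If $s_0=d$, it shows that $U<0$ on the axis near $d$. Since $b(d)<0$ excludes (3.2), either $U(d)<0$ and $y'(d)>0$, or $d$ is a branch point as in Lemma 3.1(b).

*Perturbation.* Consider a nearby zero of $\mathcal F$. Its coefficients $h,\kappa,Z_s$ are uniformly close to the given ones. By Lemma 2.3 and continuous dependence in (2.6), its functions $y,v$ extend to a neighbourhood of $\overline{\mathcal R}$ with a small disc about any branch point removed. There they are close to the given functions, together with their derivatives.

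They are real on the surface, on the top, and on the axis up to this disc. For the given wave, Hopf's lemma gives $y_s\ne0$ on these open segments and $y_{ss}\ne0$ at $0$ and $i\pi$. Together with Lemma 3.1(c) and the strict inequalities above, this shows that $\operatorname{Im}y>0$ persists outside the disc. Inside it we use the regular system (3.3). The perturbed solution again has the form of Lemma 3.1(b), which gives $\operatorname{Im}y>0$ in an upper half-disc of uniform size.

Finally, the perturbed $\operatorname{Im}U$ equals $vy_x\ge0$ on the surface, vanishes on the top, and is non-negative on the axis by (3.1). On the wall, its outward derivative has the sign of $\operatorname{Im}(y-h)>0$. By the maximum principle, $\operatorname{Im}U\ge0$. Therefore $\operatorname{Im}v\ge0$ on $\partial\mathcal R$, and hence in $\mathcal R$. ∎

## 6. Proof of main results

### 6.1. The global curve

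*Proof of Theorem 1.1.* We apply Theorem 2.4. Let $\mathcal Q_j$ be the set on which the norm is at most $j$ and the inequalities defining $\mathcal U$ hold with margin $1/j$. Lemmas 2.2 and 2.3 give (i)–(iii), and Proposition 5.3 gives (v).

Along the local curve, (2.6) shows that $y/\tau$ and $(v+q)/\tau$ converge near $\overline{\mathcal R}$ to positive multiples of $\cosh s$. They are real on three sides, so the small waves are Pick waves. For $n\ge2$, $\operatorname{Im}\cosh ns$ changes sign in $\mathcal R$. This gives (iv), and we obtain a curve of Pick waves which leaves every $\mathcal Q_j$.

For a Pick wave, $y(ix)$ is strictly decreasing and $d+y>0$. The bounds on $Z_s$ in Section 4 give $0<X(x)<\pi$ for $0<x<\pi$. So $Z$ maps $\partial\mathcal R$ bijectively onto a Jordan curve, and $Z$ is injective on the strip. Lemma 2.1 now gives (a). Evaluating (2.5) along the top shows that $\gamma=d^2+o(1)$.

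We claim that the Pick waves with $s_0\ge a>0$ lie in a single $\mathcal Q_j$. By (4.2) and Lemma A.1(a), their functions $y,v$ are uniformly bounded in a fixed neighbourhood of $t=0$, and so are precompact. It suffices to check (2.2) for a limit.

If a limit had $v(0)=0$, then $v$ would be non-decreasing and non-positive on $(0,a)$. It would vanish identically, contrary to $q\asymp\varepsilon$. Next, $Z_s\ge\frac12$ on the axis, wall and top. On the rest of $\overline{\mathcal R}$ we have $\operatorname{Im}Z_s<0$, unless $Z_s\equiv1$. This proves the claim.

Hence $s_0\to0$ as $\tau\to\infty$. By (4.3), $D(0)\lesssim D(s_0)$. Lemma 4.3 and Proposition 4.2 then give $|U(0)|\lesssim X(s_0)^2\lesssim s_0^{2\beta}\to0$. ∎

### 6.2. The extreme wave

*Proof of Theorem 1.2(a) and (b).* Fix $d\ge d_0$. Constants may now depend on the sequence.

*Step 1: the limit.* By Proposition 4.2, $|Z_s|\lesssim|s|^{\beta-1}$ near the crest, and the functions $v(ix)$ are equicontinuous. Along a subsequence, $Z$ converges uniformly on the closed strip and $v$ converges uniformly on the surface. By (4.2) and Lemma A.1(a), we may assume that $y,v$ converge in $\mathcal R$ and across the surface away from the crests, and that $h,\kappa$ converge locally uniformly away from the crests.

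In the limit $v(0)=0$, while $v$ has mean $-q<0$. So $v$ is non-constant and $\alpha>0$. By Proposition 5.1, $y$ is non-constant too. As in Section 6.1, $Z$ is injective, $y$ is strictly monotone, and $v$ and $Z_s$ do not vanish away from the crests. Thus (2.5) solves (1.1) away from the crests. Proposition 4.2 gives $E\lesssim X$, which is the upper bound in (b).

We also have
$$\liminf_{j\to\infty}m_j(L)>0\quad\text{for every }0<L\le1.\tag{6.1}$$
Otherwise (4.3) would make the limit real and analytic on $(0,L)$, with $v$ increasing from $v(0)=0$. It would then continue as a real solution along the whole axis, with $U>0$ and $y'\ge0$. This gives $b=Uy'+\frac12U'^2\ge0$, contradicting (5.3).

*Step 2: truncation.* In Steps 2 and 3 we work with the $j$th wave, for large $j$. Redefine $D(u)=D(1)$ for $u\ge1$. For small $L$, put $\mu_L(u)=m(\min(u,L))/D(u)$ and
$$y_L(s)=\int_0^L\frac{s^2\,d\sigma(u)}{u^2-s^2},\qquad v_L(s)=v(0)+\frac2\pi\int_0^\infty\frac{s^2\mu_L(u)\,du}{u(u^2-s^2)}.$$
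On the quarter circle $|s|=1$,
$$\operatorname{Im}y_L\lesssim L^2\operatorname{Im}s^2,\qquad\operatorname{Im}v_L\lesssim L^{2\beta}(\tfrac\pi2-\arg s).$$
On the other hand, $\operatorname{Im}y\gtrsim\operatorname{Im}s^2$ by Harnack's inequality, and $\operatorname{Im}v\gtrsim\frac\pi2-\arg s$ by (6.1) at $\frac12$.

We may therefore fix $L$, independently of $j$, so that $y^\sharp=y-y(0)-y_L$ and $v^\sharp=v-v_L$ have non-negative imaginary parts in the quarter disc. These functions vanish at $0$, and they are real and non-decreasing as functions of $s^2\in(-1,L^2)$. In particular, $|y_L(ix)|\le E(x)$ and $|v_L(ix)|\le|v(ix)|$.

We claim that, for almost every $u>0$,
$$\operatorname{Im}(v_Ly_L)(u)\le\frac1{D(u)}\int_0^{\min(u,L)}\operatorname{Re}y_L\,dm.\tag{6.2}$$
For $u<L$, (3.1) shows that the right-hand side exceeds the left by
$$v^\sharp\nu+\frac1D\int_0^u\big(y^\sharp(u)-y^\sharp(t)\big)\,dm(t)\ge0.$$
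For $u>L$, the left-hand side is $m(L)y_L(u)/D(u)$, and $y_L(u)\le-\sigma(0,L]$. Since $dm=\frac\pi2tD\,d\sigma$ and $D$ is decreasing, symmetrisation gives
$$\int_0^L\big(\operatorname{Re}y_L+\sigma(0,L]\big)\,dm=\frac\pi4\int_0^L\!\!\int_0^L tu\,\frac{uD(t)-tD(u)}{u^2-t^2}\,d\sigma(t)\,d\sigma(u)\ge0.$$
The symmetrisation is justified because $\nu\in L^2$ vanishes near $0$. This proves (6.2).

*Step 3: a positive kernel.* Let $0<x<L$, and put
$$k(u)=\frac{x^2}{u(u^2+x^2)},\qquad g(t)=t^3D(t)\int_t^\infty\frac{k(u)}{D(u)}\,du.$$
The even function $v_Ly_L$ vanishes at $0$ and grows at most logarithmically. Cauchy's formula, (6.2) and another symmetrisation give
$$(v_Ly_L)(ix)=-\frac2\pi\int_0^\infty k\operatorname{Im}(v_Ly_L)\,du\ge\frac12\int_0^L\!\!\int_0^L\frac{g(t)-g(u)}{t^2-u^2}\,d\sigma(t)\,d\sigma(u).\tag{6.3}$$

We show that $g$ is increasing. Let
$$\theta=\frac1{D(t)}\int_0^2\frac{tu\,d\sigma(u)}{(u+t)^3}\in[0,1],\qquad\text{so that}\quad\frac{t\,\partial_tD}D=-2\theta+O(t).$$
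For $\lambda\ge1$, put $\xi=1-\lambda^{-2}$. By convexity, $(u+t)^2/(u+\lambda t)^2\le1-\xi t/(u+t)$. So (4.3) gives
$$D(\lambda t)/D(t)\le1-\theta\xi+O(t^{1/2})\qquad(1\le\lambda\le t^{-1/2}).$$
Since $k(\lambda t)\ge\lambda^{-3}k(t)$, we find that, uniformly as $t\to0$,
$$
\begin{aligned}
1+\frac{\partial_tg}{t^3k}&\ge\big(3-2\theta+O(t)\big)\int_1^\infty\frac{D(t)}{D(\lambda t)}\frac{d\lambda}{\lambda^3}\\
&\ge\frac{3-2\theta}2\Big(1+\frac\theta2+\frac{\theta^2}3+\frac{\theta^3}4\Big)-o(1)\ \ge\ \frac{25}{24}-o(1).
\end{aligned}
$$
After decreasing $L$, we have $\partial_tg\gtrsim t^2x^2/(t^2+x^2)$ on $(0,L)$. Write $T(t)=\sigma(0,\min(t,L)]$. Then (6.3) gives
$$|v(ix)|E(x)\gtrsim x^2\int_x^L\frac{T\,d\sigma}t.$$
Using also $T(x)\lesssim E(x)\lesssim X(x)$ and (4.9),
$$I(x):=x\int_x^\infty\frac{T^2}{t^2}\,dt=T(x)^2+2x\int_x^L\frac{T\,d\sigma}t\lesssim\Big(X(x)+\frac{|v(0)|}x\Big)E(x).$$
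By (6.1), $I(x)\ge xT(L)^2/L\gtrsim x$. By (4.4) and the Cauchy–Schwarz inequality,
$$X(x)\lesssim x+x\int_x^\infty\frac T{t^2}\,dt\lesssim I(x)^{1/2}.$$
Letting $j\to\infty$, we obtain $X^2+x\lesssim XE$ for the limiting wave. Therefore
$$E(x)\asymp X(x)\gtrsim x^{1/2},\tag{6.4}$$
which is the lower bound in (b).

Suppose that $\limsup E/X<1$. Then for some $\zeta>\frac12$, the bounded harmonic function $\arg(Z-Z(0))-\zeta\arg s$ is non-negative on the imaginary side of a small quarter disc and zero on the real side. It is therefore at least $-C\operatorname{Im}s^2$ near $0$. Taking normal derivatives on the axis and integrating gives $Z(x)-Z(0)\lesssim x^\zeta$. This contradicts (6.4), and (b) is proved.

*Step 4: the velocity.* By (6.4) and Proposition 4.2, $E(x/\Lambda)\le E(x)/2$ for some fixed $\Lambda$. Hence $N\asymp X$. It follows from (4.3) that $|Z_s|\asymp X(|s|)/|s|$ in a right half-disc: use the real part when $|\arg s|\le\pi/6$, and the imaginary part elsewhere. Similarly, $r=|Z-Z(0)|\asymp X(|s|)$.

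Now (4.10), with $\rho=0$ and $c=y(0)$, and Lemma A.1(a) give
$$h-c=O(r),\qquad h'=O(1),\qquad\kappa^c=O(r^2),\qquad(\kappa^c)'=O(r).$$
Up to a constant, (2.5) is unchanged when $(\eta,h,\kappa)$ is replaced by $(\eta-c,h-c,\kappa^c)$. So $|\nabla V|+|P|\lesssim r$. On the surface, $|V|=|vZ_s|\lesssim r^2$, and integrating along the arcs $|s|=\text{const}$ gives (a). ∎

### 6.3. The angle

*Proof of Theorem 1.2(c).* Suppose that $E/X\to\cot\phi$. By (b), $0<\phi<\pi/2$. Put $\zeta=2\phi/\pi$, $c=y(0)$ and $a_\ell=Z(\ell)-Z(0)$, and consider the rescalings
$$\frac{Z(\ell s)-Z(0)}{a_\ell},\quad\frac{y(\ell s)-c}{a_\ell},\quad\frac{U(\ell s)}{a_\ell^2},\quad\frac{h(\ell s)-c}{a_\ell},\quad\frac{\kappa^c(\ell s)}{a_\ell^2}.$$
By the estimates above, they converge along subsequences as $\ell\to0$. We denote the limits again by $Z,y,U,h,\kappa$. They satisfy (2.3) in the first quadrant, and $h,\kappa$ are real on the axis.

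The bounded harmonic function $\arg Z$ equals $0$ and $\phi$ on the two sides of the quadrant. So $Z=s^\zeta$ and $y=-\cos\phi\,e^{-i\phi}Z$. By Step 4, $h=O(|Z|)$ and $U=O(|Z|^2)$. On the axis,
$$\operatorname{Im}U=\int_0^Z\operatorname{Im}y\,dZ=\tfrac12\sin\phi\cos\phi\,Z^2.$$
The function $\big(U-\frac i2\sin\phi\,e^{-i\phi}Z^2\big)/Z_s$ is thus real on both sides of the quadrant, and it is $O(|s|^{1+\zeta})$. By reflection it is entire, and it vanishes because $1<1+\zeta<2$. Therefore
$$h=-Z,\qquad\kappa=\tfrac12\cos\phi\,(\cos\phi+3i\sin\phi)\,e^{-2i\phi}Z^2.$$
Since $\kappa$ is real on the axis, $3\sin\phi\cos2\phi=\cos\phi\sin2\phi$. Hence $\cos2\phi=\frac12$, and the angle $2\phi$ is $60^\circ$. Then $\kappa=\frac34Z^2$, and (2.5) gives $\overline V=-Z^2/4$ and $P=2X$. This is (1.2). ∎

## Appendix A. Two elementary lemmas

**Lemma A.1.** *Let $a\in\mathbb R$, $\ell>0$ and $n\in\mathbb N$.*

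(a) *If $F$ is holomorphic near the disc $|s-a|\le\ell$ and $|F|\le(\ell/|\operatorname{Im}s|)^n$ on its boundary, then $|F|\le C_{n,\vartheta}$ for $|s-a|\le\vartheta\ell$, where $\vartheta<1$.*

(b) *Suppose $F$ is holomorphic in the upper half-disc and continuous up to the boundary, apart from an integrable power singularity on the diameter. If the same bound holds on the semicircle, then*
$$\Big|\int_{a-\ell}^{a+\ell}\big(\ell^2-(u-a)^2\big)^nF(u)\,du\Big|\le C_n\ell^{2n+1}.$$

*Proof.* On the circle, $|\ell^2-(s-a)^2|=2\ell|\operatorname{Im}s|$. Apply the maximum principle, or Cauchy's theorem, to $(\ell^2-(s-a)^2)^nF$. ∎

**Lemma A.2.** *Let $h,b$ be holomorphic near a compact smooth arc. Let $U$ be a non-vanishing solution of (2.7) along the arc with one endpoint removed. Then $U$ and $UU'^2$ have finite limits at that endpoint. If the limit of $U$ is nonzero, then $U$ continues holomorphically across it.*

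*Proof.* We have
$$(UU'^2-2bU+h'U^2)'=h''U^2-2b'U.\tag{A.1}$$
If $W$ is the running maximum of $1+|U|$ along the arc, then $|UU'^2|\le CW^2$. So $|(U^{3/2})'|\le CW$, and $W$ is bounded by Gronwall's inequality. Thus $U^{3/2}$ is Lipschitz, and both limits exist by (A.1). If the limit of $U$ is nonzero, then $U'$ is bounded and the local existence theorem applies. ∎
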